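\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{trm}{Theorem}[section]
\newtheorem{prop}[trm]{Proposition}
\newtheorem{lm}[trm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[trm]{Definition}

\def\OO{\mathcal{O}}
\def\PP{\mathbb{P}}
\def\cM{\mathcal{M}}
\def\mm{\overline{\mathcal{M}}}
\def\cR{\mathcal{R}}
\def\rr{\overline{\mathcal{R}}}
\def\tC{\widetilde{C}}
\def\tS{\widetilde{S}}
\def\tA{\widetilde{A}}
\def\tG{\widetilde{G}}
\def\tx{\widetilde{x}}
\def\tpsi{\widetilde{\psi}}
\def\ram{\mathrm{ram}}
\def\eps{\varepsilon}
\DeclareMathOperator{\mult}{mult}

\begin{document}
\title{Uniruledness of the moduli space of Prym curves of genus 10}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the moduli space $\cR_{10}$ of Prym curves of genus $10$ is uniruled. The largest genus for which $\cR_g$ was known to be uniruled is $9$.
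\end{abstract}

\section{Introduction}

The moduli space $\cR_g$ parametrizes pairs $[C,\eta]$, where $C$ is a smooth complex curve of genus $g$ and $\eta$ is a line bundle of order two, or equivalently connected \'etale double covers of $C$. Since the work of Mumford \cite{Mum74} and Beauville \cite{Bea77}, it has been used to study Abelian varieties by means of the Prym map $\cR_g\to\mathcal{A}_{g-1}$. For instance, Donagi \cite{Don84} deduced the unirationality of $\mathcal{A}_5$ from that of $\cR_6$. This led to the problem of determining the Kodaira dimension of $\cR_g$ for every $g$.

Farkas and Ludwig \cite{FL10} proved that $\cR_g$ is of general type for large $g$. After the papers \cite{Bru16}, \cite{FJP24} and \cite{Far26}, which treat the genera $15$, $13$ and $16$, this is known for all $g\geq 13$. In the other direction, $\cR_g$ is unirational for $g\leq 7$, see \cite{FV16} and the references therein. Farkas and Verra showed that $\cR_8$ and $\cR_9$ are uniruled in \cite{FV16} and \cite{FV24}. These results leave open the genera $10$, $11$ and $12$.

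By \cite{BDPP13}, a smooth projective variety is uniruled if its canonical class is not pseudoeffective. Uniruledness can therefore be detected by curves that sweep out only a proper subvariety. This is the strategy of \cite{FV16} and \cite{FV24}, and of the recent proof \cite{FV26} that $\cM_{16}$ is uniruled. Pencils sweeping out boundary divisors are also used in \cite{AB21}. One ingredient of \cite{FV26}, which comes from \cite{Ver05} and \cite{BV05}, is that a curve embedded in $\PP^6$ by a special line bundle moves on any smooth intersection of four quadrics containing it.

In this paper we show that $\cR_{10}$ is uniruled, see Theorem \ref{main}. We restrict a hypothetical pluricanonical form to the boundary, where it gives rise to effective divisors on moduli spaces of ramified double covers. For the birational geometry of those spaces we refer to \cite{Bud21} and \cite{LKV23}. An equivariant version of the construction of \cite{BV05} provides pencils of ramified covers in genus $6$, $7$ and $9$. The last two pencils have members with a triple point, and so they pass through boundary strata of codimension three. The pencil in genus $6$ forces the form to vanish along a deep stratum. The other two carry this vanishing to the pentagonal divisor in genus $9$, where its order turns out to be too large.

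\section{Admissible double covers}

This section collects the facts on moduli of double covers that we need. All divisors have rational coefficients, and a class is called effective if a positive multiple of it is a line bundle with a nonzero section.

Let $\rr_{g,b,n}$ be the stack of connected admissible double covers $\pi\colon\tC\to C$, where $C$ has genus $g$, the $b$ smooth ramification points $\tx_1,\ldots,\tx_b$ are ordered, and $n$ further points $\tx_{b+1},\ldots,\tx_{b+n}$ of $\tC$ are marked. We put $x_i=\pi(\tx_i)$, write $\iota$ for the covering involution, and omit final indices equal to zero. This is a smooth proper Deligne--Mumford stack, and its map to $\mm_{g,b+n}$ has finite fibres, see \cite{ACV03} and \cite{SvZ20}.

A smooth cover with branch divisor $B=x_1+\cdots+x_b$ corresponds to a line bundle $\xi$ with $\xi^2\cong\OO_C(B)$. When one point of $B$ travels around a loop, $\xi$ changes by the corresponding $2$-torsion point. Hence square roots of this kind form an irreducible family as soon as one of the points moves freely. We will use this remark several times. In particular, $\rr_{g,b,n}$ is irreducible for $b>0$.

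A node of $C$ is \emph{ramified} if it has a single preimage. Each node of $C$ contributes a local coordinate $t$ on $\rr_{g,b,n}$, namely the smoothing parameter of a node above it. The smoothing parameter of the node of $C$ is $t^2$ in the ramified case and $t$ otherwise. Let $\delta^{\ram}$ be the class of the reduced divisor of covers with a ramified node. Let $\lambda$, $\psi_i$ and $\delta$ be the pullbacks of the Hodge, cotangent and total boundary classes of $\mm_{g,b+n}$. By the Hurwitz formula, the canonical class of the stack is
\begin{equation}\label{can}
K=13\lambda+\sum_i\psi_i-2\delta+\delta^{\ram}.
\end{equation}
We denote by $\tpsi_i$ the class of the cotangent line of $\tC$ at $\tx_i$. Thus $\psi_i=2\tpsi_i$ for $i\leq b$ and $\psi_i=\tpsi_i$ for $i>b$.

In all boundary strata considered below, every component of $C$ has connected preimage. Such a stratum is the image of a gluing map from a product $\mathcal{Y}$ of stacks of the same kind. Locally this map identifies $\mathcal{Y}$ with $\{t_1=\cdots=t_s=0\}$. Its conormal bundle is the direct sum of the line bundles spanned by the $dt_k$. These have classes $\tpsi'_k+\tpsi''_k$, given by the cotangent lines to the two branches of a node of $\tC$.

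\begin{lm}\label{leading}
Let $D$ be an effective divisor of class $K+\sum a_i\tpsi_i+\eps\lambda$, having multiplicity $\mu$ along the image of $\mathcal{Y}$. Then there are rational numbers $\alpha_k\geq0$ with sum $\mu$ and an effective divisor $D_\alpha$ on $\mathcal{Y}$ of class
\[ K_{\mathcal{Y}}+\sum_i a_i\tpsi_i+\sum_{k=1}^s(1+\alpha_k)(\tpsi'_k+\tpsi''_k)+\eps\lambda. \]
For suitable $m$, the divisor $mD_\alpha$ is defined by the coefficient of $\prod t_k^{m\alpha_k}$ in a local equation of $mD$.
\end{lm}
\begin{proof}
The lowest order term of an equation of $mD$ is a nonzero section of the $m\mu$-th symmetric power of the conormal bundle, twisted by $\OO(mD)$. This is a direct sum of line bundles indexed by monomials. We take a nonzero component and apply adjunction.
\end{proof}

Restricting $D_\alpha$ to a general slice, we obtain an effective divisor on each factor of $\mathcal{Y}$.

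Our pencils may have members that are not nodal, so we enlarge the moduli stack.

\begin{defi}
A \emph{planar cover} is a connected reduced projective curve $\tC$ with planar singularities, together with an involution $\iota$ having finitely many fixed points, such that:
\begin{enumerate}
\item Near a singular fixed point, $\tC$ has an equation $f(u,v)=0$ with $f$ even, and $\iota(u,v)=(-u,-v)$.
\item The $b$ smooth fixed points are marked, as are $n$ smooth points in distinct free orbits, and $\omega_{\tC}$ twisted by the marked orbits is ample.
\end{enumerate}
We denote by $\mathcal{U}_{g,b,n}$ the stack of planar covers for which $C=\tC/\iota$ has arithmetic genus $g$.
\end{defi}

\begin{lm}\label{planar}
The algebraic stack $\mathcal{U}_{g,b,n}$ is smooth. It contains $\rr_{g,b,n}$ as an open substack whose complement has codimension at least two.
\end{lm}
\begin{proof}
The deformation space of a reduced curve with planar singularities is smooth, and it is smooth over the product of the deformation spaces of the singularities. Taking fixed loci of $\iota$ gives the same statements for equivariant deformations. For a pair of singularities exchanged by $\iota$, the non-nodal deformations have codimension at least two, as usual. At a fixed singularity we deform $f$ by even functions. Passing through the origin with a degenerate quadratic part imposes two conditions. Even polynomials have arbitrary $2$-jets away from the origin, so having a non-nodal singularity elsewhere also imposes two conditions. Finally, a nodal planar cover is admissible.
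\end{proof}

It follows that effective divisors, and relations between divisor classes, extend uniquely to $\mathcal{U}_{g,b,n}$. The quotient curves $C$ are Gorenstein, so their dualizing sheaves define $\lambda$ and $\kappa=\langle\omega,\omega\rangle$ there, and Mumford's relation $\delta=12\lambda-\kappa$ remains valid. The divisor of class $\delta^{\ram}$ has local equation $\prod f(0,0)=0$, with one factor for each singular fixed point.

\section{Pencils on canonical surfaces}

We now construct the three families of planar covers on which the proof rests.

\begin{defi}
A \emph{datum} is a smooth cover $\pi\colon\tC\to C$ in $\cR_{g,b}$ together with an effective divisor $N$ on $C$, of one of the following types:
\begin{enumerate}
\item[I.] $(g,b)=(6,4)$ and $\deg N=1$.
\item[II.] $(g,b)=(7,4)$, $N=x_1+x_2$ and $h^0(C,N)=1$.
\item[III.] $(g,b)=(9,2)$, $\deg N=5$, $N\geq x_1$ and $h^0(C,N)=2$.
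\end{enumerate}
\end{defi}

The data of each type form an irreducible family. This needs an argument only for type III. There the family is a determinantal locus, all of whose components have dimension at least $25$. The data for which $|N|$ has a base point depend on at most $24$ parameters. The others form an irreducible family, by the irreducibility of the space of maps of degree $5$ to $\PP^1$. This family dominates the irreducible divisor $P\subset\rr_{9,2}$ defined as the closure of the locus where $C$ is smooth and has a $g^1_5$.

Given a datum, put $M=\omega_C(-N)$. For all three types we have $h^0(M)=5$ and $\chi(M\otimes\xi^{-1})=2$. Let $\iota$ act on $\PP^6$ by
\[ (z_0:\cdots:z_4:y_1:y_2)\mapsto(z_0:\cdots:z_4:-y_1:-y_2). \]
An \emph{invariant quadric} is one with equation $Q(z)+Q'(y)=0$.

\begin{defi}
A datum is \emph{regular} if it has the following properties:
\begin{enumerate}
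\item We have $h^0(\pi^*M)=7$, and $\pi^*M$ embeds $\tC$ equivariantly in $\PP^6$.
\item The invariant quadrics restrict onto $H^0(C,M^2)$.
\item Four invariant quadrics through $\tC$ meet in a smooth surface $\tS$.
\end{enumerate}
\end{defi}

Regularity is an open condition. As $h^0(M^2)=13,14,14$ for the three types, the surface $\tS$ is unique for types II and III.

Being smooth, $\tS$ misses the line $z=0$ and meets the space $y=0$ in $16$ reduced points, where $\iota$ acts on the tangent plane as $-1$. We have $H^1(\OO_{\tS})=0$ and an equivariant isomorphism $\omega_{\tS}\cong\OO_{\tS}(1)$. If $R=\sum\tx_i$ is the ramification divisor, adjunction gives
\[ \OO_{\tC}(\tC)\cong\OO_{\tC}(R+\pi^*N). \]
Hence the invariant sections of $\OO_{\tS}(\tC)$ form a linear system $\Lambda$ of dimension $h^0(N)$, which cuts out $R+\pi^*|N|$ on $\tC$. Let $\Gamma\subseteq\Lambda$ be the pencil through $\tC$ with base scheme $R+\pi^*N$. The members of $\Lambda$ have odd local equations at the points $\tx_i$ and even local equations at the other fixed points. If $x_i\in N$, then exactly one member of $\Gamma$ is singular at $\tx_i$, and we call it \emph{special}.

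Our aim is to prove the following statement.

\begin{prop}\label{existence}
A general datum of each type is regular, and for a general choice of $\tS$ the following hold.
\begin{enumerate}
\item[(a)] If $x_i\in N$, the corresponding special member is reduced, has an ordinary triple point at $\tx_i$ and is smooth at the other base points. Its strict transform in the blow-up at $\tx_i$ is connected.
\item[(b)] Every member of $\Gamma$ is reduced.
\end{enumerate}
\end{prop}

We will find examples among bidouble covers of a del Pezzo surface. A specialization of canonical surfaces to double covers of K3 surfaces is used for a similar purpose in \cite{FV26}.

Let $\Sigma\subset\PP^4$ be a smooth quartic del Pezzo surface with hyperplane class $H$. Choose lines on it with $\ell_1\cdot\ell_2=0$ and $\ell_1\cdot\ell_3=1$, and consider curves in the following classes:
\[
\begin{array}{c|ccc|ccc}
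 & A & G & G' & \deg A & g(A) & A\cdot G\\ \hline
\mathrm{I} & 2H-\ell_1 & \ell_1 & 0 & 7&3&3\\
\mathrm{II} & 2H-\ell_1+\ell_2 & \ell_1 & \ell_2 & 8&4&3\\
\mathrm{III} & 2H-\ell_1 & \ell_1+\ell_3 & \ell_3 & 7&3&4
\end{array}
\]
In each case $A+G\sim 2H+G'$, and $A$ is ample because it is positive on all lines. We take $A$ general in its linear system. We take $B=x_1+\cdots+x_b$ general on $A$, except that for type II we require $x_1\in\ell_1$ and $x_2\in\ell_2$. For type III we let $G$ be the conic through $x_1$. Thus $G$ is smooth, transverse to $A$ and disjoint from $G'$. The set $G\cap B$ is empty for type I and equals $\{x_1\}$ otherwise.

Choose a square root $\zeta$ of $\OO_A(B)$ and put $L=\OO_A(H)\otimes\zeta^{-1}$. The tuples $(A,B,\zeta)$ form an irreducible family, and we take a general one.

\begin{lm}\label{bundle}
The bundle $L$ is base point free and $H^0(L(-G))=H^1(L(-G))=0$. For type II we also have $H^0(\zeta)=0$.
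\end{lm}
\begin{proof}
No translate $\Theta$ of the theta divisor of $A$ contains a coset of the $2$-torsion subgroup. Indeed, the $2$-torsion translates of $2\Theta$ span $|2\Theta|$, because the theta group acts irreducibly, and $|2\Theta|$ has no base points. Since $\deg L(-G)=g(A)-1$, and $\deg\zeta<g(A)$, this proves the vanishing statements.

For type I, the bundle $L$ is a general line bundle of degree $5$ in genus $3$. For type III it has degree $2g(A)$. In both cases it is base point free. For type II it is nonspecial of degree $6$, so it has a base point only if $L\cong\omega_A(w-w')$ for some points $w,w'$. The image of $A\times A$ under the difference map is a cycle of class $\theta^2$. As $x_3$ and $x_4$ vary, $L$ describes a translate of the preimage of $-W_2(A)$ under multiplication by $2$. This surface has class $8\theta^2$, so it is not contained in that image.
\end{proof}

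Let $s_B$ be the canonical section of $\OO_A(B)$. Since $H^1(\Sigma,2H-A)=0$, for $s_1,s_2\in H^0(L)$ we can choose $q_1,q_2,q_{12}\in H^0(\Sigma,2H)$ with
\[ q_1|_A=s_Bs_1^2,\qquad q_2|_A=s_Bs_2^2,\qquad q_{12}|_A=s_Bs_1s_2. \]
They are unique for type II. For types I and III they are unique up to adding multiples of the equation $q_0$ of $A+\ell_1$. We make all these choices general.

By Lemma \ref{bundle}, sections of $L$ take arbitrary values on $A\cap G$, and also on $A\cap\ell_1$. A quadric on a line is determined by three values, and a quadric on the conic $G$ is determined by four values up to a multiple of $q_0$. Therefore $q_1|_G$ and $q_2|_G$ are general among the sections vanishing on $G\cap B$, and likewise for $\ell_1$.

\begin{lm}\label{branch}
The curves $D_i=\{q_i=0\}\subset\Sigma$ are smooth and meet transversally.
\end{lm}
\begin{proof}
Consider types I and III first. The base points of the pencil $\langle q_i,q_0\rangle$ are finitely many smooth points of $A+\ell_1$, so $D_i$ is smooth by Bertini's theorem. On $D_1$, the pencil $\langle q_2,q_0\rangle$ has the reduced base scheme $B$. Hence its general member is reduced.

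Now consider type II. The tuples $(A,B,\zeta,Y)$ with $Y\in|L|$ form an irreducible variety $\mathcal{F}$ of dimension $11+2+2=15$. Each of them determines a curve $D\in|2H|$ with $D|_A=2Y+B$. As $L$ is base point free, the general $Y$ is reduced and disjoint from $B$, and monodromy permutes its points transitively.

The general $D$ is reduced. Otherwise, write $D=2D'+D''$ with $D''$ reduced and $D'\neq0$. Then $D'|_A$ is a nonzero subdivisor of $Y$, and it equals $Y$ by monodromy. Thus $L$ is restricted from $\Sigma$. This is impossible, since $L$ varies continuously when $A$ is fixed.

The pairs $(D,B)$, where $x_1\in\ell_1$, $x_2\in\ell_2$ and $B\subset D$ imposes independent conditions on $|2H|$, form an irreducible variety of dimension $14$. Consider a general fibre of the map from $\mathcal{F}$ to this variety. Along it, $A$ keeps passing through $B$. At each point of $Y$ it either stays tangent to $D$ or keeps passing through a singular point of $D$. Hence its first order motions are sections of
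\[ \OO_A(A-Y-B)\cong\omega_A\otimes\zeta^{-1}, \]
and this bundle has only one section by Lemma \ref{bundle}. The fibre thus has dimension at most one, and the map is dominant. In particular, the general $D$ is smooth of genus $5$.

The triples $(D,B,J)$ with $D$ smooth and $J^2\cong\OO_D(2H-\ell_1+\ell_2-B)$ also form an irreducible variety, finite over the previous one. So $(D,B,\OO_D(Y))$ is a general such triple. The bundle $J=\OO_D(Y)$ has degree $6$ and hence at least two sections. Its base points form a proper subset of $Y$ which is invariant under monodromy, so there are none. Now $J'=\OO_D(2H-B)\otimes J^{-1}$ satisfies $J'^2\cong\OO_D(2H+\ell_1-\ell_2-B)$. Thus $(D,B,J')$ is a general triple for the construction with $\ell_1$ and $\ell_2$ interchanged, and $J'$ is base point free as well.

Finally, fix a general $s_1$, with zero divisor $Y$. As $s_2$ varies, $q_{12}$ runs through all quadrics on $\Sigma$ containing $Y+B$. They cut out on $D_1$ the system $Y+B+|J'|$, whose general member is reduced. Replacing $s_2$ by $s_2+\tau s_1$ replaces $q_2|_{D_1}$ by $(q_2+2\tau q_{12})|_{D_1}$, which therefore has simple zeros for general $\tau$.
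\end{proof}

\begin{lm}\label{example}
A general datum of each type is regular and satisfies part (a) of Proposition \ref{existence}. For type III it also satisfies part (b).
\end{lm}
\begin{proof}
Let $\tS\subset\PP^6$ be defined by the two equations of $\Sigma$ together with $y_1^2=q_1$ and $y_2^2=q_2$. It is smooth by Lemma \ref{branch}. Let $\rho\colon\tS\to\Sigma$ be the projection, of degree $4$. The double cover $\tA\to A$ defined by $\zeta$ embeds in $\tS$ by $y_i=\sqrt{s_B}\,s_i$. We have $\rho^*A=\tA+\tA^*$, where $y_1y_2=q_{12}$ on $\tA$ and $y_1y_2=-q_{12}$ on $\tA^*$. By the generality of the $q_i|_G$, the curve $\tG=\rho^*G$ is irreducible. It is smooth, except for a node at $\tx_1$ for types II and III. Consider the effective divisors
\[ F_0=\tA+\tG,\qquad F_1=\mathrm{div}(q_{12}+y_1y_2)-\tA^*+\rho^*G'. \]
Their difference is the divisor of an invariant rational function, because $A+G\sim 2H+G'$.

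The singular points of $F_0$ are the points of $\tA\cap\tG$. At those which do not lie over $B$ we have $q_{12}+y_1y_2=2y_1y_2\neq0$, so they are not on $F_1$. In particular, $F_0$ and $F_1$ have no common component. For types II and III there is also the point $\tx_1$. Here $y_1,y_2$ are local coordinates and $q_{12}$ is a function of $y_1^2,y_2^2$. So $q_{12}+y_1y_2$ has order exactly two, and $F_1$ is smooth at $\tx_1$. By Bertini's theorem, a general member $\tC$ of $\langle F_0,F_1\rangle$ is smooth. It is connected because $F_0$ is reduced and connected. The fixed points on it are those on $F_0$, namely the $\tx_i$.

The curve $F_0$ has arithmetic genus $13,15,18$ and degree $18,20,22$ for the three types. Hence $C=\tC/\iota$ has genus $6,7,9$, and $\OO_{\tC}(1)=\pi^*M$ with $\deg M=9,10,11$.

We check the cohomological conditions on $F_0$, from which they pass to $\tC$ by semicontinuity. We have $H^0(\tG,\OO(1))=H^0(G,H)\oplus\langle y_1,y_2\rangle$. The kernel of the restriction from $H^0(F_0,\OO(1))$ to this space is
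\[ H^0(A,H-G)\oplus H^0(A,L(-G)). \]
The second summand is zero. The first has dimension $5-h^0(G,H)$, since $A$ is linearly normal in $\PP^4$ and $A\cap G$ has the same span as $G$. As $\tA$ spans $\PP^6$, the linear forms restrict isomorphically onto $H^0(F_0,\OO(1))$.

The invariant quadrics on $\tS$ form the $14$-dimensional space $H^0(\Sigma,2H)\oplus\langle y_1y_2\rangle$. One that vanishes on $\tG$ cannot involve $y_1y_2$. So those vanishing on $F_0$ form the space $H^0(\Sigma,2H-A-G)=H^0(\Sigma,-G')$, of dimension $1,0,0$. Comparing dimensions, the invariant quadrics restrict onto $H^0(C,M^2)$.

By adjunction, $F_0$ cuts out on $\tC$ a divisor $R+\pi^*N$ with $N\in|\omega_C\otimes M^{-1}|$. From $h^0(M)=5$ we get $h^0(N)=1,1,2$. For types II and III, the curve $F_0$ is singular at $\tx_1$, so $x_1\in N$. For type II, the curve $F_1\geq\rho^*\ell_2$ is singular at $\tx_2$, so $x_2\in N$. We have thus found a regular datum of each type.

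For types II and III, the special member at $\tx_1$ is $F_0$. The smooth curve $\tA$ meets the node of $\tG$ with multiplicity two, so the triple point is ordinary. The irreducible curves $\tA$ and $\tG$ also meet elsewhere. Hence (a) holds for $i=1$. This condition is open, so it holds for a general datum. For type II the case $i=2$ follows by interchanging the labels $x_1$ and $x_2$.

It remains to prove (b) for type III. We claim that the net $\Lambda$ of our example has only finitely many nonreduced members. Their multiple components cannot cover $\tS$. If they did, the map defined by $\Lambda$ would have a curve of degree at least two as its image, and the general member would be reducible. Nor can infinitely many members contain the same curve twice. Such members would fill a line of $\Lambda$, which would meet the line $\tA+\rho^*|G|$, and the latter consists of reduced curves. This proves the claim. After replacing $\tC$ by a general member of $\Lambda$, the pencil $\langle F_0,\tC\rangle$ satisfies (b), and this condition is again open.
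\end{proof}

\begin{proof}[Proof of Proposition \ref{existence}]
We are left with (b) for types I and II. Let $T$ be the smooth variety parametrizing regular data, together with an equivariant embedding and a surface $\tS$. Suppose that for a general point of $T$ the pencil has a nonreduced member $F$. By (a), it is not special, so it is smooth along the base scheme $Z$. As $F$ is connected, it has a point $z\notin Z$ where a multiple component meets another component.

Let $f$ be the ratio of the equations of $F$ and $\tC$, and let $\mu$ be its order at $z$. Put $h=f/f_{\mathrm{red}}$, where $f_{\mathrm{red}}$ is a local equation of $F_{\mathrm{red}}$. Then
\begin{equation}\label{order}
1\leq\mathrm{ord}_z\,h\leq\mu-2.
\end{equation}
If $z$ is fixed by $\iota$, we may assume that $h$ is even. Indeed, if $h$ is odd then $f_{\mathrm{red}}$ is odd, of order at least three, and we can multiply $h$ by an odd coordinate without losing \eqref{order}. The class of $h$ in the sheaf $T^1_F=\OO/(f,f_u,f_v)$ is supported at $z$. Together with its image under $\iota$, it extends by zero to an invariant global section. As $F$ has dimension one, there is an equivariant deformation $F'$ of $F$ over $\mathbb{C}[\tau]/(\tau^2)$ which is given near $z$ by $f+\tau h$.

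We show that $F'$ is a member of the pencil attached to a tangent vector of $T$. The fixed points $\tx_i$ extend uniquely, so $Z$ extends to an invariant divisor $Z'\subset F'$ of the same form. We have $\OO_F(1)=\omega_F(-Z)$. The space $H^0(\OO_F(Z))$ is spanned by the canonical section, which extends to $F'$. By duality all sections of $\omega_F(-Z)$ extend, so $\omega_{F'}(-Z')$ embeds $F'$ in $\PP^6$. The invariant part of $H^1(\mathcal{I}_F(2))=H^1(\OO_{\tS}(2)(-\tC))$ vanishes by regularity. So the four quadrics extend, and define a deformation $\tS'\supset F'$. By adjunction $\OO_{F'}(F')\cong\OO_{F'}(Z')$, and since $H^1(\OO_{\tS'})=0$, the curve $F'$ moves in a pencil with base scheme $Z'$. A member $\tC'$ of this pencil deforming $\tC$ is embedded by $\omega_{\tC'}(-Z')$, and on it $Z'$ again has the form $R+\pi^*N$ prescribed by the type. This gives the required tangent vector.

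Since our point of $T$ is general, $z$ can be moved along with it in such a way that the member through $z$ keeps multiplicity $\mu$. In coordinates centred at the moving point, $F'$ therefore has an equation $f+\tau(f_1+c)$, with $f_1\in\mathfrak{m}_z^\mu$ and $c$ constant. Thus $h\equiv f_1+c$ modulo $(f,f_u,f_v)\subseteq\mathfrak{m}_z^{\mu-1}$, which contradicts \eqref{order}.
\end{proof}

Next, we turn these pencils into families of planar covers. For a general datum, $N$ is reduced and contains exactly the branch points $x_i$ with $i\leq j$, where $j=0,2,1$ for the three types. Let $\Xi_i\subset\rr_{g,b}$ be the stratum where a rational component carrying $x_i$ meets a component of genus $g-2$ in three ramified nodes. It is the image of $\rr_{g-2,b+2}\times\rr_{0,4}$.

\begin{prop}\label{numbers}
Through a general point of $\rr_{6,4,1}$, of $\rr_{7,4}$ and of $P\subset\rr_{9,2}$ there pass complete one-parameter families of planar covers $\Gamma_{\mathrm{I}}$, $\Gamma_{\mathrm{II}}$ and $\Gamma_{\mathrm{III}}$ respectively, with the following suitably normalized degrees:
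\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|ccccc}
 & \lambda & \delta & \delta^{\ram} & (\tpsi_1,\tpsi_2,\ldots) & K\\ \hline
\Gamma_{\mathrm{I}} & 11 & 85 & 12 & (1,1,1,1,1) & -6\\
\Gamma_{\mathrm{II}} & 12 & 90 & 15 & (\frac12,\frac12,1,1) & -3\\
\Gamma_{\mathrm{III}} & 14 & 101 & \frac{31}{2} & (\frac12,1) & -\frac32
\end{array}
\]
If an effective divisor $D$ does not contain the given point, then
\begin{equation}\label{local}
D\cdot\Gamma\geq\frac12\sum_{i=1}^{j}\mult_{\Xi_i}D.
\end{equation}
Moreover, $P\cdot\Gamma_{\mathrm{III}}=-1$, and $\Gamma_{\mathrm{III}}$ misses the closure of the locus where $C$ has a separating node.
\end{prop}
\begin{proof}
By Proposition \ref{existence}, the nonspecial members of $\Gamma$ are planar covers. For type I we also mark one of the two base points above $N$.

Near the triple point $\tx_i$ of a special member, choose odd coordinates $u,v$ with $\tC=\{v=0\}$. The pencil is $f(u,v)=wv$, where $f$ is odd and its leading term $f_3$ is a cubic with distinct roots. It is not divisible by $v$, since the base scheme has length three at $\tx_i$. We make a base change of degree two, given locally by $w=r^2$, and blow up $u=v=r=0$. The new fibre consists of the strict transform of the special member and the smooth plane cubic $f_3(u,v)=r^2v$. They meet in three fixed nodes, each with smoothing parameter $r$. The fourth fixed point $(0:0:1)$ of the cubic is the marked point. The dualizing sheaf is positive on the cubic. On the strict transform of a component $\Delta$, it has degree $\deg\Delta+\tC\cdot\Delta-\mult_{\tx_i}\Delta>0$. So the new fibre is a planar cover. When $j>0$, we normalize by dividing all degrees by two.

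The strict transform is connected, so a general deformation of the new fibre preserving the three nodes is a general point of $\Xi_i$. A local equation of $mD$ thus lies in $(t_1,t_2,t_3)^{m\cdot\mult_{\Xi_i}D}$. Each $t_k$ vanishes at $r=0$, which proves \eqref{local}.

Let $S$ be obtained from $\tS/\iota$ by resolving the nodes below the $\tx_i$, with exceptional $(-2)$-curves $E_i$. We have $\omega_S^2=8$ and $\chi(\OO_S)=6$. The system $\Lambda$ descends to $|C|$, where $C\cdot E_i=1$ and $\OO_C(C)=\OO_C(N)$. Blowing up the points of $N$ gives a fibration $X\to\PP^1$. Up to the base change, it is the quotient of our family by $\iota$, the cubic being mapped to $E_i$ by $(u:v)$. Hence
\[ \lambda\cdot\Gamma=\chi(\OO_X)+g-1=g+5,\qquad \kappa\cdot\Gamma=\omega_X^2+8(g-1)=8g-\deg N, \]
which gives $\delta\cdot\Gamma$. A marked point in $N$ corresponds to an exceptional curve of $X\to S$, so $\psi_i\cdot\Gamma=1$. The other marked points correspond to the sections $E_i$, so $\psi_i\cdot\Gamma=2$. Each of the $16-b$ unmarked fixed points contributes $1$ to $\delta^{\ram}\cdot\Gamma$, and each triple point contributes $\frac32$. The last column follows from \eqref{can}.

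For type III, both $\omega_S$ and $\OO_S(C)$ are globally generated. So the dualizing sheaf of every fibre of $X$ is globally generated. This property is open and excludes separating nodes. By \cite{HM82}, the closure of the pentagonal divisor in $\mm_9$ has class $36\lambda-5\delta_0$ modulo the divisors of curves with a separating node. Therefore $P\cdot\Gamma_{\mathrm{III}}=36\cdot14-5\cdot101=-1$.
\end{proof}

\section{Effective divisors}

We apply the three families in turn and then deduce the main theorem. Throughout this section, $\eps\geq0$ is a rational number. Intersecting with $\Gamma_{\mathrm{I}}$ gives the first bound.

\begin{lm}\label{six}
If $K+\sum_{i=1}^5a_i\tpsi_i+\eps\lambda$ is effective on $\rr_{6,4,1}$, then $\sum a_i\geq6-11\eps$.
\end{lm}

\begin{lm}\label{seven}
If $K+\sum_{i=1}^4a_i\tpsi_i+\eps\lambda$ is effective on $\rr_{7,4}$, then
\[ 5(a_1+a_2)+9(a_3+a_4)\geq34-102\eps. \]
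\end{lm}
\begin{proof}
Let $D$ be an effective divisor in this class and put $\mu_i=\mult_{\Xi_i}D$. Let $\Omega$ be the stratum where a rational component carrying $x_1$ meets a component of genus $6$ in one ramified and one unramified node. It is the image of $\rr_{6,4,1}\times\rr_{0,2,1}$. Put $\nu=\mult_\Omega D$. Lemmas \ref{leading} and \ref{six} give
\begin{equation}\label{nu}
a_2+a_3+a_4+2+\nu\geq6-11\eps.
\end{equation}

Now apply Lemma \ref{leading} to $\Xi_1$. We obtain a divisor $D_\alpha$ on $\rr_{5,6}\times\rr_{0,4}$, with $\alpha_1+\alpha_2+\alpha_3=\mu_1$. The stack $\rr_{0,4}$ is a gerbe over $\mm_{0,4}\cong\PP^1$. Measured on $\PP^1$, its canonical class has degree $-2$ and each $\tpsi$ has degree $\frac12$. So $D_\alpha$ has degree $-2+\frac12(a_1+3+\mu_1)$ along the second factor.

At the $k$-th boundary point of $\rr_{0,4}$, the rational component breaks in two, with $x_1$ and the $k$-th node on the same side. The new node is unramified. Let $t$ be its smoothing parameter, and let $\beta_k$ be the multiplicity of $D_\alpha$ along $t=0$. A local equation of $mD$ then contains the monomial $t_1^{m\alpha_1}t_2^{m\alpha_2}t_3^{m\alpha_3}t^{m\beta_k}$, with a coefficient that is not identically zero. Smoothing the two ramified nodes other than the $k$-th gives a cover in $\Omega$, so $\{t_k=t=0\}$ is a branch of $\Omega$. Hence $\alpha_k+\beta_k\geq\nu$. Summing over $k$, we get
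\[ -2+\tfrac12(a_1+3+\mu_1)\geq\beta_1+\beta_2+\beta_3\geq3\nu-\mu_1. \]
Together with \eqref{nu}, this yields
\[ 3\mu_1\geq25-a_1-6(a_2+a_3+a_4)-66\eps. \]
The same holds with the indices $1$ and $2$ interchanged. On the other hand, \eqref{local} for $\Gamma_{\mathrm{II}}$ reads
\[ -3+\tfrac12(a_1+a_2)+a_3+a_4+12\eps\geq\tfrac12(\mu_1+\mu_2). \]
Eliminating $\mu_1$ and $\mu_2$ proves the lemma.
\end{proof}

We write $\Delta_0^{\ram}$ for the divisor of covers with a nonseparating ramified node, and $\delta_0^{\ram}$ for its class.

\begin{prop}\label{nine}
For $c\geq0$ and $\eps\leq\frac1{500}$, the class
\[ K+(1+c)(\tpsi_1+\tpsi_2)-c\,\delta_0^{\ram}+\eps\lambda \]
is not effective on $\rr_{9,2}$.
\end{prop}
\begin{proof}
Suppose it is the class of $pP+D$, where $p\geq0$ and $D$ is an effective divisor not containing $P$. We bound $p$ from below and from above.

Put $\mu=\mult_{\Xi_1}D$. By Proposition \ref{numbers},
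\begin{equation}\label{third}
\frac{\mu}{2}\leq D\cdot\Gamma_{\mathrm{III}}=-\frac32+\frac32(1+c)-\frac{31}{2}c+14\eps+p=p-14c+14\eps.
\end{equation}

We claim that $P$ does not contain $\Xi_1$. Let $C'$ be a general curve of genus $7$, meeting a rational curve $E$ in three general points. Suppose that $C'\cup E$ is a limit of pentagonal curves. By \cite{HM82}, it is stably equivalent to the source of an admissible cover of degree $5$ of a tree of rational curves. As $C'$ has gonality $5$, it is the whole preimage of one component of the tree. The three points are connected through $E$, so they have the same image. But $C'$ has only a one-dimensional family of $g^1_5$'s, so three general points do not lie in a fibre of any of them. This proves the claim.

It follows that $pP+D+c\Delta_0^{\ram}$ has multiplicity $\mu+3c$ along $\Xi_1$. Lemma \ref{leading} gives an effective class on $\rr_{7,4}$ as in Lemma \ref{seven}, with coefficients $1+\alpha_1$, $1+\alpha_2$, $1+\alpha_3$ and $1+c$, where $\sum\alpha_k=\mu+3c$. Averaging the inequality of that lemma over the orderings of the first three points, we obtain
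\[ \tfrac{19}{3}(3+\mu+3c)+9(1+c)\geq34-102\eps, \]
that is, $19\mu\geq18-84c-306\eps$. With \eqref{third}, this gives
\begin{equation}\label{lower}
p\geq\tfrac{9}{19}+11c-23\eps.
\end{equation}

For the upper bound we work over $\cM_9$. Its preimage in $\mm_{9,2}$ is the fibre square of the universal curve. There $\delta$ is the class of the diagonal $\Delta$, and $\psi_i=\omega_i+\Delta$, where $\omega_i$ is the relative dualizing class of the $i$-th factor. The nodes occurring over $\Delta$ are unramified. By \eqref{can}, pushing forward $D$ shows that the class
\[ (13+\eps-36p)\lambda+\tfrac{3+c}{2}(\omega_1+\omega_2)+(1+c)\Delta \]
is effective. Through a general point of $\cM_9$ there passes a complete one-parameter family of smooth curves with $\deg\lambda>0$, and its relative dualizing sheaf is nef, see \cite{ACG11}. We restrict the class above to the fibre square of this family and intersect it with $\omega_1\omega_2$. Since $\kappa=12\lambda$, we have
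\[ \lambda\,\omega_1\omega_2=256\deg\lambda,\qquad \omega_1^2\omega_2=\omega_1\omega_2^2=192\deg\lambda,\qquad \Delta\,\omega_1\omega_2=12\deg\lambda. \]
Therefore $256(13+\eps-36p)+588+204c\geq0$, and in particular
\begin{equation}\label{upper}
p\leq\tfrac{17}{40}+c+\eps.
\end{equation}
Comparing \eqref{lower} and \eqref{upper} gives $24\eps\geq\frac{9}{19}-\frac{17}{40}=\frac{37}{760}$, which is false for $\eps\leq\frac1{500}$.
\end{proof}

\begin{trm}\label{main}
The moduli space $\cR_{10}$ is uniruled. More precisely, the class $K+\eps\lambda$ is not effective on $\rr_{10}$ for $0\leq\eps\leq\frac{1}{500}$.
\end{trm}
\begin{proof}
Suppose that $D$ is an effective divisor in this class. Let $c$ be its multiplicity along $\Delta_0^{\ram}\subset\rr_{10}$. This divisor is irreducible, being the image of $\rr_{9,2}$. Lemma \ref{leading} gives an effective divisor $D_\alpha$ on $\rr_{9,2}$ of class $K+(1+c)(\tpsi_1+\tpsi_2)+\eps\lambda$.

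A point of $\rr_{9,2}$ with a nonseparating ramified node maps to a point where $\Delta_0^{\ram}\subset\rr_{10}$ has two branches $t_1=0$ and $t_2=0$. There, a local equation of $mD$ is divisible by $(t_1t_2)^{mc}$. Hence $D_\alpha-c\Delta_0^{\ram}$ is effective on $\rr_{9,2}$, contradicting Proposition \ref{nine}.

Now let $W$ be a projective resolution of the coarse moduli space of $\rr_{10}$. If $W$ is not uniruled, then $K_W$ is pseudoeffective by \cite{BDPP13}. The class $\lambda$ is big, so a multiple of $K_W+\frac1{500}\lambda$ has a nonzero section. The rational map from the smooth stack $\rr_{10}$ to $W$ is generically \'etale and defined outside codimension two. The section therefore pulls back to a nonzero section of a multiple of $K+\frac1{500}\lambda$, which we have just excluded.
\end{proof}

\end{document}
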